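# Exact Minimax Rates for $L_r$-Norm and Entropy Estimation over Hölder Classes

Claude

*Autonomous unpublished manuscript*

*Abstract:* In this paper, we determine the minimax rates, logarithmic factors included, for two nonsmooth functionals of an $s$-Hölder function on $[0,1]^d$. For the $L_r$-norm of a signal in white noise, with $r\ge1$ not an even integer, the rate is $n^{-s/(2s+d)}(\log n)^{-(s+d)/(2s+d)}$. This closes the gap left by Lepski, Nemirovski and Spokoiny (1999). For the entropy of a density that may vanish, the rate is $n^{-s/(s+d)}(\log n)^{-(s+2d)/(s+d)}+n^{-1/2}$ for every $s>0$, whereas earlier upper bounds were larger and required $s\le2$. Our estimators are multiscale versions of the U-statistics that Wu, Wang, Yan and Shao (2021) used for change point monitoring. They adapt to unknown smoothness with no loss in the rate.

## 1. Introduction

Estimating an integral functional of an unknown function is a basic problem in nonparametric statistics. For smooth functionals, the rates go back to Bickel and Ritov (1988) and Birgé and Massart (1995). For nonsmooth functionals, two standard examples have remained unresolved over Hölder classes.

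The first is the $L_r$-norm of a signal in white noise. For $d=1$, Lepski, Nemirovski and Spokoiny (1999) found the rate when $r$ is even. They also proved the upper bound $(n\log n)^{-s/(2s+1)}$ for $r=1$, and a lower bound for non-even $r$ that is smaller by a power of $\log n$. Han, Jiao and Mukherjee (2020) showed that, for non-even $r$, $(n\log n)^{-s/(2s+1)}$ is the exact rate over the larger Besov balls in which smoothness is measured in $L_p$, $r\le p<\infty$. Their lower bound does not apply to Hölder balls.

The second is the entropy $H(f)=-\int f\log f$ of a density that is not bounded away from zero. Han, Jiao, Weissman and Wu (2020) obtained the rate $(n\log n)^{-s/(s+d)}+n^{-1/2}$ for $s\le2$ and $2\le p<\infty$, leaving $s>2$ open. Over Hölder balls, Jiao, Gao and Han (2018) proved the smaller lower bound $n^{-s/(s+d)}(\log n)^{-(s+2d)/(s+d)}+n^{-1/2}$. Berrett, Samworth and Yuan (2019) allow higher smoothness, but they control the derivatives of $f$ relative to $f$ itself.

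In this article, we settle both problems. For all $d\ge1$ and $s>0$, the minimax root mean squared errors over a Hölder ball have the orders
$$\rho_n=n^{-\frac{s}{2s+d}}(\log n)^{-\frac{s+d}{2s+d}}\quad\text{for }\|f\|_r,\ r\text{ not even},\tag{1.1}$$
$$\rho_n=n^{-\frac{s}{s+d}}(\log n)^{-\frac{s+2d}{s+d}}+n^{-1/2}\quad\text{for }H(f).\tag{1.2}$$
As in earlier work, the lower bound in (1.2) needs a ball that is not too small. For $d=1$, the rate (1.1) lies strictly between the bounds of Lepski et al. (1999), and improves the upper bound by the factor $(\log n)^{1/(2s+1)}$. For $s\le2$, the first term of (1.2) improves the known upper bound by $(\log n)^{2d/(s+d)}$. For $s>2$ and $d\ge3$, the gain over the bound inherited from $s=2$ is a power of $n$. To our knowledge both upper bounds are new, as is the lower bound in (1.1).

We start from the idea of Wu, Wang, Yan and Shao (2021), who build on He et al. (2018). A sum of products over $q$ distinct observations is unbiased for a $q$-th power of the mean, and its variance involves only second moments. They use it to monitor $L_q$-norms for even $q$, calibrate it on a training sample, compute it recursively, and combine several orders. We combine about $\log n$ orders and let each factor in the product have its own resolution. For the entropy, the training sample also supplies a weight that controls the noise near the zeros of $f$.

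Several other ingredients have a history. Polynomial approximation and moment-matching priors come from Lepski et al. (1999) and Cai and Low (2011); see also Jiao et al. (2015), Wu and Yang (2016) and Kong and Valiant (2018). Han, Jiao, Weissman and Wu (2020) use U-statistics of growing order at a single bandwidth. Discarding products in which too many factors have high resolution is the sparse grid device of Smolyak (1963). Related truncations of U-statistics appear in Kerkyacharian and Picard (1996) and Robins et al. (2008). Our weight is a multiscale variant of that of Lewis (1978), constructed by an iteration in the manner of Cohen and Peng (2015).

Section 2 constructs the estimators and states the upper bounds. Section 3 gives the lower bounds, and Section 4 concludes. The proofs of the theorems are in the Supplementary Materials.

## 2. Estimating Statistics

Let $I=[0,1]^d$ and $\ell=\lceil s\rceil-1$. The Hölder ball $\Sigma(s,L)$ consists of all $f\in C^\ell(I)$ with $|f|\le L$ and
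$$|\partial^\alpha f(x)-\partial^\alpha f(y)|\le L|x-y|^{s-\ell}\qquad\text{for }|\alpha|=\ell.$$
We observe i.i.d. $Z_1,\dots,Z_n$ and estimate $\Phi(f)$ in one of two problems.

* **Norm problem.** Here $dZ_i=f\,dx+dW_i$, with standard white noises $dW_i$, and $\Phi(f)=\|f\|_r$ for some $r\ge1$. The average of the $Z_i$ is sufficient, so the minimax risk is that of the usual model $dY=f\,dx+n^{-1/2}dW$.
* **Entropy problem.** Here $Z_i$ has density $f$ and $\Phi(f)=H(f)$. Suprema over $\Sigma(s,L)$ are restricted to densities, and we set $r=1$ in formulas shared by the two problems.

Fix $0<s_0\le s_1$ and let $s\in[s_0,s_1]$. In the upper bounds, constants depend only on $(d,r,s_0,s_1)$, except that $C_L$ may also depend on $L$. Throughout, $n$ exceeds a threshold depending on these quantities and $L$. Put
$$m=\lfloor n/2\rfloor,\qquad k=\lceil\log n\rceil,\qquad\theta=2^{-s_0/2},\qquad\gamma=d/(4s_1+2d).$$
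The first $m$ observations form the main sample. The next $m$, denoted $Z_1',\dots,Z_m'$, form the training sample.

Let $\mathcal N$ be the set of powers of $2^d$ in $[n^\gamma,n]$. For $N\in\mathcal N$, partition $I$ into $N$ equal cubes $Q$, called cells. Partition each cell into $2^{jd}$ equal cubes, said to have level $j$. Let $V$ be the space of polynomials of degree at most $\lceil s_1\rceil-1$, and let $D=\dim V$. Let $V_j$ be the space of functions that agree with an element of $V$ on each cube of level $j$.

Each problem attaches an amplitude $a=a_N$ to $N$. We call $N$ *admissible* for $f$ if
$$\min_{v\in V}\sup_J|f-v|\le a\theta^{2j}\quad\text{for every }j\ge0\text{ and every cube }J\text{ of level }j.\tag{2.1}$$
By Taylor's theorem, there is a constant $C_0$ such that (2.1) holds for $f\in\Sigma(s,L)$ whenever $C_0LN^{-s/d}\le a$.

### 2.1 Multiscale U-statistics

#### 2.1.1 Estimating statistics

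Suppose that at each $x\in I$ we have jointly measurable statistics $\xi_j(x,Z)$, $j\ge0$, with means $\tau_j(x)$. We wish to estimate the powers of $t(x)=\sum_j\tau_j(x)$. For an integer $M$, define
$$U_q(x)=\frac{(m-q)!}{m!}\sum^{*}_{1\le i_1,\dots,i_q\le m}\ \sum_{j_1+\dots+j_q\le M}\ \prod_{l=1}^q\xi_{j_l}(x,Z_{i_l}),$$
where the star restricts the sum to distinct indices. For polynomials $P_x(t)=\sum_{q=q_0}^Kp_q(x)t^q$ with $q_0\ge1$ and measurable coefficients, put
$$U[P]=\sum_{q=q_0}^K\int_Ip_q(x)U_q(x)\,dx.$$

#### 2.1.2 Bias and variance

**Assumption 1.** There are $B\ge1$ and a measurable $\sigma:I\to[0,1]$ such that, for all $j$ and $x$:

1. $|\tau_j(x)|\le B\theta^j\sigma(x)$.
2. $\xi_j(x,Z)$ differs by a nonrandom quantity from a variable $\zeta_j(x,Z)$ with $E\zeta_j(x,Z)^2\le(m/k)B^{2j+2}\sigma(x)^2$.
3. $E\zeta_j(x,Z)\zeta_j(x',Z)=0$ when $x$ and $x'$ lie in different cells.

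**Theorem 1.** *Suppose Assumption 1 holds, $K\le k$, and $|P_x|\le\omega(x)$ on $[-1,1]$ for a bounded measurable $\omega$. Let $A$ be the least integer with $\theta^{A/2}\le(1-\sqrt\theta)/(12B)$. Put $M=AK$ and $\Lambda=6(4B)^{A+1}$. Then*
$$\Big|EU[P]-\int_IP_x(t(x))\,dx\Big|\le2^{-K}\int_I\omega\sigma^{q_0},\qquad\operatorname{Var}U[P]\le\Lambda^{2K}\sum_Q\Big(\int_Q\omega\sigma^{q_0}\Big)^2.$$

Thus the smoothing bias is exponentially small in the degree, while the variance is inflated by only an exponential factor. Averaging over cells absorbs this factor.

In each application below, the proof supplies constants $B\ge1$ and $T\ge1$. We take $M=AK$ and $K=\lfloor c\log n\rfloor$, with the constant $c\in(0,1]$ small enough that
$$\Lambda^KN^{-1/(2r)}\le2^{-K}\qquad\text{for all }N\in\mathcal N.\tag{2.2}$$

#### 2.1.3 Recursive computation

The recursion of Wu et al. (2021) extends by tracking the total level. Start from $S_i(0,\nu)=1\{\nu=0\}$ and $S_0(q,\nu)=0$ for $q\ge1$, and update
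$$S_i(q,\nu)=S_{i-1}(q,\nu)+\sum_{j=0}^\nu\xi_j(x,Z_i)S_{i-1}(q-1,\nu-j).$$
Then $U_q(x)=\binom mq^{-1}\sum_{\nu\le M}S_m(q,\nu)$. Given the $\xi_j$, all orders at a point $x$ cost $O(n\log^3n)$ operations.

### 2.2 Estimation of the $L_r$-norm

#### 2.2.1 Estimating statistics

Put $a=(kN/m)^{1/2}$ and $\varepsilon_N=a/K$. Let $G_j(x,y)$ be the kernel of the orthogonal projection $\Pi_j$ of $L_2(I)$ onto $V_j$, and let $G_{-1}=0$. Define
$$u(x)=\frac1m\sum_{i=1}^m\int G_0(x,y)\,dZ_i'(y),$$
$$\xi_j(x,Z)=\frac1a\Big\{\int(G_j-G_{j-1})(x,y)\,dZ(y)-u(x)1\{j=0\}\Big\}.$$
Let $P_x^*$ be the best uniform approximation of degree $K$ to $t\mapsto|u(x)+at|^r$ on $[-T,T]$. It depends continuously on $u(x)$. With $P_x=P_x^*-P_x^*(0)$, set
$$\widehat S=\int_IP_x^*(0)\,dx+U[P],\qquad\widehat\Phi_N=\max(\widehat S,0)^{1/r}.$$

#### 2.2.2 Asymptotic properties

**Theorem 2.** *There are constants $\lambda,\kappa>0$ such that, for every $f\in\Sigma(s,L)$ and every admissible $N\in\mathcal N$,*
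$$P\big(|\widehat\Phi_N-\|f\|_r|>\lambda\varepsilon_N\big)\le n^{-\kappa}.$$

### 2.3 Estimation of the entropy

#### 2.3.1 Estimating statistics

Put $a=kN/m$, $\varepsilon_N=a/K^2$, $g=f/a$ and $d\mu=N\,dx$. A cube of level $j$ has $\mu$-measure $2^{-jd}$, and $mf\,dx=kg\,d\mu$.

On a cell $Q$, use the affine coordinates that identify it with $I$. Let $\mathcal U_Q$ be the set of $v\in V$ whose monomial coefficients are integer multiples of $1/D$ and which satisfy $1\le v\le n$ on $Q$. Define the pilot estimate $u$ on $Q$ as a maximizer over $\mathcal U_Q$ of
$$\mathcal L(v)=\sum_{i:Z_i'\in Q}\log v(Z_i')-k\int_Qv\,d\mu.$$

A smooth density can be tiny on one part of a cell and much larger on another. An ordinary projection would carry noise from the second part into the first, so we use a weighted one. For a bounded measurable $w\ge1$, let $G_j^w$ be the reproducing kernel of $V_j$ in $L_2(d\mu/w)$. If $J$ is the cube of level $j$ containing $x$, then
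$$G_j^w(x,x)=\max\Big\{v(x)^2:v\in V,\ \int_Jv^2w^{-1}d\mu\le1\Big\}.\tag{2.3}$$

**Proposition 1.** *There is a bounded measurable $w\ge u$ such that*
$$w(x)^2=u(x)^2+\sum_{j\ge0}2^{-jd}\theta^{2j}G_j^w(x,x)\qquad\text{for all }x\in I.\tag{2.4}$$

*Proof of Proposition 1.* Let $\mathcal Tw$ be the square root of the right side. By (2.3), $\mathcal T$ is monotone. For a constant function $\bar w$, equivalence of norms on $V$ gives $G_j^{\bar w}(x,x)\le C2^{jd}\bar w$. Hence $(\mathcal T\bar w)^2\le n^2+C\bar w\le\bar w^2$ when $\bar w$ is large. The iterates $\mathcal T^iu$ therefore increase to a limit $w\le\bar w$. On each cube the Gram matrices converge to a positive definite limit, so the kernels converge. Monotone convergence in the sum gives (2.4). ∎

Fix this $w$, write $G_j=G_j^w$ and $G_{-1}=0$, and define
$$\zeta_j(x,z)=\frac mk\,\frac{(G_j-G_{j-1})(x,z)}{w(x)w(z)},\qquad\xi_j=\zeta_j-1\{j=0\}.$$
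With $\psi(t)=(1+t)\log(1+t)-t$, we have the identity
$$-H(f)=\int f\log(aw)+1-\int aw+\int aw\,\psi(g/w-1),\tag{2.5}$$
where the integrals are with respect to Lebesgue measure. Let $P^*$ be the best uniform approximation of degree $K-2$ to $\psi(t)/t^2$ on $[-1,T]$, and put $P_x(t)=aw(x)t^2P^*(t)$. Our estimator is
$$\widehat\Phi_N=-\frac1m\sum_{i=1}^m\log\{aw(Z_i)\}-1+\int aw-U[P].$$

#### 2.3.2 Asymptotic properties

**Theorem 3.** *There are constants $\lambda,\kappa>0$ such that, for every density $f\in\Sigma(s,L)$ and every admissible $N\in\mathcal N$,*
$$P\big(|\widehat\Phi_N-H(f)|>\lambda\varepsilon_N\big)\le n^{-\kappa}+\frac{C_L}{n\varepsilon_N^2}.$$

### 2.4 Combining multiple grids

We choose $N$ by the method of Lepski (1990), in the interval form of Goldenshluger and Nemirovski (1997). Fix an integer $b\ge4$ with $\kappa(b+1)\ge5$. Split the data into $2b+1$ equal groups, discarding any remainder. Carry out the construction in each group, with the group size in place of $n$. Let $\widetilde\Phi_N$ be the median of the resulting estimates, and put
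$$\mathcal I_N=[\widetilde\Phi_N-\lambda\varepsilon_N,\ \widetilde\Phi_N+\lambda\varepsilon_N].$$
Take the smallest $N\in\mathcal N$ for which $\bigcap_{N'\ge N}\mathcal I_{N'}$ is nonempty. Let $\widehat\Phi$ be the midpoint of this intersection, truncated to $[-n,n]$. It depends on neither $s$ nor $L$.

**Theorem 4.** *In both problems, for all $s\in[s_0,s_1]$, $L>0$ and all large $n$,*
$$\sup_{f\in\Sigma(s,L)}E\{\widehat\Phi-\Phi(f)\}^2\le C_L\rho_n^2,$$
*where $\rho_n$ is given by (1.1) or (1.2), respectively.*

The marginals of a Hölder density are Hölder. The upper bound (1.2) therefore also holds for the mutual information between two blocks of coordinates.

## 3. Minimax Lower Bounds

**Theorem 5.** *Let $s>0$. In the norm problem, let $L>0$ and suppose that $r\ge1$ is not an even integer. In the entropy problem, suppose that $L\ge L_0(s,d)$. Then*
$$\liminf_{n\to\infty}\ \rho_n^{-2}\inf_{\widehat\Phi}\sup_{f\in\Sigma(s,L)}E\{\widehat\Phi-\Phi(f)\}^2>0.$$

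The entropy part is due to Jiao, Gao and Han (2018). We include a proof because one construction covers both problems. The functions in that proof vanish near the boundary of $I$, so the rates are unchanged under periodic or vanishing boundary conditions.

Theorems 4 and 5 establish (1.1) and (1.2). In particular, the entropy can be estimated at the rate $n^{-1/2}$ over such a ball if and only if $s\ge d$.

## 4. Summary and Conclusion

In this article, we found the exact minimax rates for non-even $L_r$-norms and for the entropy over Hölder balls, in every dimension and at every smoothness. The nonparametric terms are smaller than those known for Besov balls with $p<\infty$. Our estimators exploit the fact that a Hölder condition makes the fine-scale terms decay at every point, and not only on average.

Some questions remain. Firstly, we have not determined the asymptotic constants. Secondly, our argument does not cover the entropy over Besov balls with $s>2$ and $p<\infty$. Thirdly, the constant $c$ in $K=\lfloor c\log n\rfloor$ is small, and we make no claim about performance at moderate sample sizes.

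## Supplementary Materials

We use two classical facts from approximation theory; see DeVore and Lorentz (1993).

* *Jackson's theorem.* If $\varphi^{(\ell)}$ is Hölder on $[-T,T]$ with exponent $\alpha\in(0,1]$ and constant $R$, then for $K>\ell$ some polynomial of degree $K$ is uniformly within $C(\ell,T)RK^{-\ell-\alpha}$ of $\varphi$.
* *Bernstein's lemma.* A polynomial of degree $K$ bounded by $1$ on $[-1,1]$ is bounded by $3^K$ inside the ellipse with foci $\pm1$ and semiaxes $5/3$ and $4/3$. By Cauchy's estimate on the unit circle, its coefficients are at most $3^K$ in absolute value.

**Proof of Theorem 1.** Bernstein's lemma gives $|p_q|\le3^K\omega$. Write $\mathbf j=(j_1,\dots,j_q)$ and $|\mathbf j|=\sum_lj_l$. Since the sample indices are distinct, $EU_q=\sum_{|\mathbf j|\le M}\prod_l\tau_{j_l}$. Hence
$$|EU_q-t^q|\le(B\sigma)^q\sum_{|\mathbf j|>M}\theta^{|\mathbf j|}\le\theta^{M/2}\Big(\frac B{1-\sqrt\theta}\Big)^K\sigma^{q_0}.$$
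Multiply by $3^K\omega$, integrate, and sum over at most $K\le2^K$ values of $q$. The choice of $A$ gives the bias bound.

For the variance, fix $q$ and $\mathbf j$, and write $\xi_j=\tau_j+\tilde\xi_j$. Expanding the product shows that the centered contribution of $(q,\mathbf j)$ to $U[P]$ is a sum over nonempty $S\subset\{1,\dots,q\}$. The term for $S$ is the average, over ordered tuples of $|S|$ distinct observations, of
$$\Psi_S\big((z_l)_{l\in S}\big)=\int_Ip_q(x)\prod_{l\notin S}\tau_{j_l}(x)\prod_{l\in S}\tilde\xi_{j_l}(x,z_l)\,dx.$$
This kernel has mean zero in each argument. Two tuples therefore give uncorrelated terms unless they use the same set of observations. By the Cauchy–Schwarz inequality, the second moment of the average is at most
$$\binom m{|S|}^{-1}E\Psi_S^2\le(|S|/m)^{|S|}E\Psi_S^2\le(k/m)^{|S|}E\Psi_S^2.$$

Let $\Psi_S'$ be the same kernel with $\zeta$ in place of $\tilde\xi$. Centering in each argument is an orthogonal projection that maps $\Psi_S'$ to $\Psi_S$, so $E\Psi_S^2\le E(\Psi_S')^2$. By Assumption 1(3), the contributions of different cells to $\Psi_S'$ are orthogonal. Minkowski's inequality within each cell gives
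$$E(\Psi_S')^2\le(m/k)^{|S|}\,9^KB^{2(M+K)}\Gamma^2,\qquad\Gamma^2=\sum_Q\Big(\int_Q\omega\sigma^{q_0}\Big)^2.$$
Each term thus has standard deviation at most $3^KB^{M+K}\Gamma$. There are at most $2^K$ values of $q$, $\binom{M+q}q\le2^{M+K}$ values of $\mathbf j$, and $2^K$ sets $S$. The total standard deviation is at most $6^K(4B)^{M+K}\Gamma=\Lambda^K\Gamma$. ∎

**Proof of Theorem 2.** Equivalence of norms on $V$ and scaling give $G_j(x,x)\le CN2^{jd}$. For $x\in J$ and $v$ as in (2.1), the Cauchy–Schwarz inequality gives
$$|\Pi_j(f-v)(x)|\le\{G_j(x,x)|J|\}^{1/2}a\theta^{2j}.$$
Hence $\|\Pi_jf-f\|_\infty\le Ca\theta^{2j}$.

In a cellwise orthonormal basis of $V_0$, the $ND$ coefficients of $u-\Pi_0f$ are centered normal with variance $1/m$. With probability at least $1-1/n$, all of them are at most $C(k/m)^{1/2}$ in absolute value. On this event, $\|u-f\|_\infty\le Ta$ for a constant $T\ge1$. We condition on such a training sample.

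We then have $t=(f-u)/a\in[-T,T]$ and $|\tau_j|\le C\theta^j$. The variables $\zeta_j=\xi_j-\tau_j$ are centered and independent across cells, with
$$E\zeta_j^2\le G_j(x,x)/a^2\le C2^{jd}m/k.$$
So Assumption 1 holds with $\sigma=1$ and a constant $B$.

The derivative of order $\lceil r\rceil-1$ of $t\mapsto|u(x)+at|^r$ is Hölder with exponent $r-\lceil r\rceil+1$ and constant $Ca^r$, whatever the value of $u(x)$. By Jackson's theorem, $P_x^*$ has error at most $C\varepsilon_N^r$. It follows that we may take $\omega=Ca(|f|+a)^{r-1}$ and $q_0=1$ in Theorem 1.

Put $F=\|f\|_r$ and $\Delta=\varepsilon_N(F+\varepsilon_N)^{r-1}$. Since $a(F+a)^{r-1}\le K^r\Delta$, Hölder's inequality gives
$$\int_I\omega\le CK^r\Delta,\qquad\max_Q\int_Q\omega\le CN^{-1/r}K^r\Delta.$$
The product of these two bounds dominates $\sum_Q(\int_Q\omega)^2$. By Theorem 1 and (2.2),
$$|E\widehat S-F^r|\le C\Delta,\qquad\operatorname{Var}\widehat S\le CK^{2r}4^{-K}\Delta^2.$$
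Hence $|\widehat S-F^r|\le C\Delta$, except with probability at most $1/n+CK^{2r}4^{-K}\le n^{-\kappa}$.

Finally, for $y\ge0$ we have $|y-F|^r\le|y^r-F^r|$ and $F^{r-1}|y-F|\le|y^r-F^r|$. Apply the first inequality if $F\le\varepsilon_N$ and the second otherwise, with $y=\widehat\Phi_N$. In both cases $|\widehat\Phi_N-F|\le C\varepsilon_N$. ∎

**Proof of Theorem 3.** We first control the pilot and the weight, then verify Assumption 1, and finally bound the bias and variance.

*Step 1: the pilot.* Fix a cell $Q$. By (2.1), some element of $V$ is within $1$ of $g$ on $Q$. Round its coefficients to multiples of $1/D$ and add $3$. The result $v^*$ satisfies
$$g+1\le v^*\le g+5.$$
Since $g\le Ln^{1-\gamma}$, we have $v^*\in\mathcal U_Q$ for large $n$. For $v\in\mathcal U_Q$, apply Markov's inequality to $\exp[\{\mathcal L(v)-\mathcal L(v^*)\}/2]$ and use $1+y\le e^y$:
$$\begin{aligned}P\{\mathcal L(v)\ge\mathcal L(v^*)\}&\le\exp\Big[k\int_Q\Big\{g\big(\sqrt{v/v^*}-1\big)-\frac{v-v^*}2\Big\}d\mu\Big]\\&\le\exp\Big[5k-\frac k2\int_Q(\sqrt v-\sqrt{v^*})^2d\mu\Big].\end{aligned}$$
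There are at most $n$ cells, and $|\mathcal U_Q|\le(Cn)^D$. Since $k\ge\log n$, a union bound gives a constant $C_1$ such that, with probability at least $1-1/n$,
$$\int_Q(\sqrt u-\sqrt{v^*})^2d\mu\le C_1\qquad\text{for every }Q.\tag{S.1}$$
We condition on such a training sample.

*Step 2: the weight.* Put $\sigma=(1-u^2/w^2)^{1/2}\in[0,1]$. The restriction of $V_j$ to $Q$ has dimension $2^{jd}D$, so $\int_QG_j(x,x)w(x)^{-1}d\mu=2^{jd}D$. Therefore (2.4) gives
$$\int_Q\sigma^2w\,d\mu=\frac D{1-\theta^2},\qquad G_j(x,x)^{1/2}\le2^{jd/2}\theta^{-j}\sigma(x)w(x).\tag{S.2}$$
Taking $v=1$ in (2.3) shows that $G_0(x,x)\ge1$. Hence $\sigma w\ge1$.

Let $R^2=\int_Q(v^*-u)^2w^{-1}d\mu$. By (2.3) and (S.2), $|v^*-u|\le R\sigma w$ on $Q$. Consequently
$$(\sqrt u+\sqrt{v^*})^2\le2(u+v^*)\le(4+2R)w.$$
Now (S.1) implies $R^2\le C_1(4+2R)$, so $R\le C$. For $t=g/w-1$ we obtain
$$|t|\le\frac{|g-v^*|}w+\frac{|v^*-u|}w+1-\frac uw\le5\sigma+R\sigma+\sigma^2\le T\sigma,\tag{S.3}$$
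with a constant $T\ge1$. In particular, $t\in[-1,T]$ and $g\le(1+T)w$.

*Step 3: Assumption 1.* Let $\Pi_j$ be the projection onto $V_j$ in $L_2(d\mu/w)$. For $x$ in a cube $J$ of level $j$, choose $v\in V$ with $|g-v|\le\theta^{2j}$ on $J$. Using $w\ge1$, $\sigma w\ge1$ and (S.2),
$$|\Pi_jg-g|(x)\le\theta^{2j}+G_j(x,x)^{1/2}\Big\{\int_J\frac{(g-v)^2}w\,d\mu\Big\}^{1/2}\le2\theta^j\sigma(x)w(x).$$
Since $mf\,dx=kg\,d\mu$, we have $E\zeta_j=(\Pi_jg-\Pi_{j-1}g)/w$, with $\Pi_{-1}=0$. Together with (S.3), this gives $\sum_j\tau_j=t$ and $|\tau_j|\le C\theta^j\sigma$.

The spaces $V_j$ are nested, so $G_j-G_{j-1}$ is itself a reproducing kernel. Using $g\le(1+T)w$,
$$E\zeta_j(x,Z)^2\le\frac mk(1+T)\frac{(G_j-G_{j-1})(x,x)}{w(x)^2}\le\frac mk(1+T)2^{jd}\theta^{-2j}\sigma(x)^2.$$
Also, $\zeta_j(x,z)=0$ unless $x$ and $z$ lie in the same cell. Assumption 1 therefore holds with a constant $B$.

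*Step 4: approximation.* For $y=(1-\cos z)/2$,
$$\log y=-2\log2-2\sum_{j\ge1}\frac{\cos jz}j.$$
Multiplication by $y$ takes second differences of the coefficients, so $y\log y$ has cosine coefficients $O(j^{-3})$. Its approximation error at degree $K$ is thus $O(K^{-2})$ on $[0,1]$, and by rescaling on $[0,1+T]$.

Using a smooth cutoff that equals one near $-1$ and vanishes on $[-1/2,T]$, write
$$\psi(t)/t^2=\alpha_1(t)(1+t)\log(1+t)+\alpha_2(t),\qquad\alpha_1,\alpha_2\in C^\infty[-1,T].$$
Approximate each of the three functions on the right at degree $\lfloor K/2\rfloor-1$, using Jackson's theorem for $\alpha_1$ and $\alpha_2$. This shows that
$$|t^2P^*(t)-\psi(t)|\le Ct^2/K^2\qquad\text{on }[-1,T].\tag{S.4}$$

*Step 5: bias and variance.* Apply Theorem 1 with $q_0=2$ and $\omega=Caw$. By (S.2) and (S.3),
$$\int_Q\omega\sigma^2dx\le Ca/N,\qquad\int_Iaw\,t^2dx\le Ca.$$
By (2.5) and (S.4), the bias of $\widehat\Phi_N$ is at most $Ca/K^2+C2^{-K}a\le C\varepsilon_N$. By (2.2), $\operatorname{Var}U[P]\le C4^{-K}a^2$.

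For the linear term, the inequality $(1+t)\log^2(1+t)\le t^2$ gives
$$\int f\log^2(aw)\le2\int f\log^2f+2\int aw\,t^2\le C_L+Ca.$$
By Chebyshev's inequality, $\widehat\Phi_N$ differs from its conditional mean by more than $\varepsilon_N$ with probability at most
$$CK^44^{-K}+\frac{CK^4}{am}+\frac{C_L}{n\varepsilon_N^2}.$$
Since $am=kN\ge n^\gamma$, adding the failure probability from Step 1 proves the theorem. ∎

**Proof of Theorem 4.** The group size is of order $n$, so the splitting changes only constants. Let $N_*$ be the smallest $N\in\mathcal N$ with $C_0LN^{-s/d}\le a_N$. It exists for large $n$, and every $N\ge N_*$ is admissible. Up to factors depending on $L$, it equals $(n/\log n)^{d/(2s+d)}$ in the norm problem and $(n/\log n)^{d/(s+d)}$ in the entropy problem. In both cases,
$$\varepsilon_{N_*}+n^{-1/2}\le C_L\rho_n.$$

If $\Phi(f)\notin\mathcal I_N$, then at least $b+1$ of the independent estimates err by more than $\lambda\varepsilon_N$. For $N\ge N_*$, Theorems 2 and 3 therefore give
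$$\pi_N:=P\{\Phi(f)\notin\mathcal I_N\}\le C_L\big[n^{-5}+\min\{1,(n\varepsilon_N^2)^{-5}\}\big].$$

If all intervals with index at least $N$ contain $\Phi(f)$, the selected intersection lies in $\mathcal I_N$, and the error is at most $2\lambda\varepsilon_N$. Consecutive values of $\varepsilon_N$ have ratio $2^{d/2}$ or $2^d$. The error never exceeds $2n$. Splitting according to the largest $N\ge N_*$ at which coverage fails, if there is one,
$$E\{\widehat\Phi-\Phi(f)\}^2\le C\varepsilon_{N_*}^2+C\sum_{N\ge N_*}\varepsilon_N^2\pi_N+4n^2\pi_{\max\mathcal N}.$$
Since $\varepsilon_N$ is geometric and bounded, the sum is at most $C_L/n$. Since $\varepsilon_{\max\mathcal N}\ge1/(C\log n)$, so is the last term. ∎

**Proof of Theorem 5.** In this proof $K=20k$, and constants may depend on $s$ and $L$. Note that
$$\sum_{q>K}\frac{(2k)^q}{q!}\le\sum_{q>K}(e/10)^q\le n^{-20}.\tag{S.5}$$

*Step 1: moment matching.* Let $F(y)=|y|^r$ in the norm problem and $F(y)=y^2\log y^2$ in the entropy problem. We claim that some real Schwartz function $\varphi$ has Fourier transform vanishing on $[-1,1]$ and satisfies $\int F\varphi\ne0$.

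Suppose not. Such functions $\varphi$ are orthogonal to polynomials, and each dilate of $F$ is a multiple of $F$ plus a polynomial. By dilating and taking real and imaginary parts, $F$ annihilates every Schwartz function whose Fourier transform vanishes near zero. The Fourier transform of $F$ is then supported at zero, so $F$ is a polynomial. This is a contradiction.

Since $\int\varphi=0$, we can scale $\varphi$ so that its positive and negative parts are the densities of variables $Y_+$ and $Y_-$. Put $\vartheta_\pm=\sin(Y_\pm/K)$ in the norm problem and $\vartheta_\pm=\sin^2\{Y_\pm/(2K)\}$ in the entropy problem. For $q\le K$, the $q$-th powers of these functions have frequencies in $[-1,1]$. Hence
$$E\vartheta_+^q=E\vartheta_-^q\qquad(0\le q\le K).\tag{S.6}$$
In the norm problem, dominated convergence shows that $K^rE|\vartheta_\pm|^r$ tend to the distinct limits $E|Y_\pm|^r$. In the entropy problem, apply dominated convergence to $4K^2\vartheta_\pm\log(4K^2\vartheta_\pm)$ and use (S.6) with $q=1$. This gives
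$$4K^2\{E\vartheta_+\log\vartheta_+-E\vartheta_-\log\vartheta_-\}\to\int F\varphi\ne0.\tag{S.7}$$

Fix a smooth density $\beta$ supported in the interior of $I$. For a dyadic grid of side $h$, with $N=h^{-d}$ cells, let $\beta_Q(x)=\beta\{(x-x_Q)/h\}$, where $x_Q$ is the lower corner of $Q$. Put $a=c_0h^s$. For small $c_0$, the function $a\sum_Q\vartheta_Q\beta_Q$ lies in $\Sigma(s,L/2)$ whenever all $|\vartheta_Q|\le1$. Our two priors take the $\vartheta_Q$ to be independent copies of $\vartheta_+$ or of $\vartheta_-$.

We use the usual testing argument. Suppose the two marginal laws of the data have total variation distance $o(1)$. Suppose also that, under the two priors, $\Phi(f)$ is within $o_P(\Delta_n)$ of two numbers at distance $\Delta_n$. Then, under one of the priors, any estimator errs by at least $\Delta_n/4$ with probability at least $1/2-o(1)$.

*Step 2: the norm.* Let $f=a\sum_Q\vartheta_Q\beta_Q$. Choose the largest dyadic $h$ with $\eta^2:=na^2h^d\|\beta\|_2^2\le k$, so that $h\asymp(k/n)^{1/(2s+d)}$. By sufficiency, the data reduce to independent normal variables with means $\eta\vartheta_Q$ and variance one.

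Expand their likelihood ratios with respect to the standard normal law in Hermite polynomials. By the Cauchy–Schwarz inequality, (S.6) and (S.5), the $L_1$ distance between the two mixtures in one cell is at most
$$\Big\{\sum_{q\ge0}\frac{\eta^{2q}}{q!}(E\vartheta_+^q-E\vartheta_-^q)^2\Big\}^{1/2}\le2n^{-10}.$$
Summing over the $N\le n$ cells gives total variation distance $o(1)$.

Moreover, $\|f\|_r^r=a^r\|\beta\|_r^rN^{-1}\sum_Q|\vartheta_Q|^r$ and $K^{2r}/N\to0$. By Chebyshev's inequality, $K\|f\|_r/a$ converges in probability to different constants under the two priors. Thus $\Delta_n\asymp a/K$, which is (1.1).

*Step 3: the entropy.* Fix a smooth density $f_0$ supported in the interior of $I\cap\{x_1>1/2\}$, and choose $L_0$ with $f_0\in\Sigma(s,L_0/2)$. Summing only over the $N/2$ cells in the other half, put
$$\tilde f=f_0+a\sum_Q\vartheta_Q\beta_Q,\qquad S=ah^d\sum_Q\vartheta_Q,\qquad f=\frac{\tilde f}{1+S}.$$
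Then $f$ is a density in $\Sigma(s,L)$. Choose the largest dyadic $h$ with $\eta:=2nah^d\le k$, so that $h\asymp(k/n)^{1/(s+d)}$.

A Poisson process of intensity $2n\tilde f$ has at least $n$ points with probability tending to one, uniformly in the $\vartheta_Q$. Given their number, the points are i.i.d. from $f$. It therefore suffices to apply the testing argument to this process.

The counts in the perturbed cells are sufficient, and they are independent Poisson variables with means $\eta\vartheta_Q$. Expand $e^{-\eta\vartheta}(\eta\vartheta)^j/j!$ in powers of $\vartheta$ and use (S.6). The $L_1$ distance between the two mixtures in one cell is at most
$$\sum_{i+j>K}\frac{\eta^{i+j}}{i!\,j!}=\sum_{q>K}\frac{(2\eta)^q}{q!}\le n^{-20}.$$
The total variation distance is again $o(1)$.

Let $S'=ah^d\sum_Q\vartheta_Q\log\vartheta_Q$. Since the supports are disjoint,
$$H(f)=\log(1+S)+\frac{H(f_0)+S\{H(\beta)-\log a\}-S'}{1+S}.$$
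We have $0\le S\le a\to0$, and $S$ has the same mean under both priors. The standard deviations of $S$ and $S'$ are at most $aN^{-1/2}$. Replacing them by their means therefore changes $H(f)$ by $O_P(aN^{-1/2}\log n)=o_P(a/K^2)$. By (S.7), $\Delta_n\asymp a/K^2$, which is the first term of (1.2).

Finally, let $f_1$ be the reflection of $f_0$ in the hyperplane $x_1=1/2$. The density $(1-p)f_0+pf_1$ lies in $\Sigma(s,L)$ and has entropy $H(f_0)-p\log p-(1-p)\log(1-p)$. For $p=1/4$ and $p=1/4+n^{-1/2}$, the entropies differ by order $n^{-1/2}$, while the Kullback–Leibler divergence between the laws of the samples stays bounded. Le Cam's two-point bound gives the second term of (1.2). ∎
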